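\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{\bf The Classification of Locally Quasiconvex Coxeter Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{example}{\medskip\noindent{\bf Example\ }}{\medskip}
\newenvironment{proof}{\noindent{\bf Proof:\ }}{\hfill$\square$\bigskip}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ve}{\varepsilon}
\begin{document}
\maketitle

\section{Introduction}

A group is {\it locally quasiconvex} if it is word hyperbolic and all of its
finitely generated subgroups are quasiconvex. The local quasiconvexity problem
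for Coxeter groups asks which Coxeter diagrams define such groups. Sufficient
conditions were obtained with the perimeter method by Schupp \cite{Schupp},
McCammond and Wise \cite{McW}, and Mart\'{\i}nez-Pedroza and Wise \cite{MPW},
and with sectional curvature by Wise \cite{Wise}. Jankiewicz and Wise \cite{JW}
related sectional curvature to the Euler characteristics of standard parabolic
subgroups. Fisher, Linton, and S\'anchez-Peralta \cite{FLS} recently proved
their conjecture that these Euler characteristics decide coherence. All of
these results concern two-dimensional Coxeter systems, in which any three
generators generate an infinite group. For hyperbolic Coxeter groups that are
not locally quasiconvex, see \cite{DL} and \cite{JNW}.

In this paper, we solve the problem for every Coxeter system $(W,S)$ of finite
rank. The group $W$ is locally quasiconvex if and only if every standard
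parabolic subgroup that is not virtually cyclic has negative Euler
characteristic and has a nerve with no rational homology above degree one. For
right-angled groups the condition on Euler characteristics is enough. We also
determine the Coxeter groups with the {\it Howson property}, that the
intersection of any two finitely generated subgroups is finitely generated, and
the Coxeter groups in which every finitely generated subgroup is undistorted.
Each criterion is a finite computation with the Coxeter diagram.

The proofs rest on a way of writing the constant function $1$ as a sum of
functions of finite energy, each of which is odd with respect to a reflection.
Bourdon and Kleiner \cite{BK1}, \cite{BK2} studied the separation of boundary
points of a hyperbolic group by functions of finite energy, and used
reflections to show that in a hyperbolic Coxeter group the obstructions are
limit sets of parabolic subgroups. Our Separation Theorem is a result of the
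same kind that does not assume hyperbolicity.

Notation and background are collected in \S 2. In \S 3, we give a relatively
hyperbolic structure to each Coxeter group with positive first $L^2$-Betti
number. In \S 4, we prove the Separation Theorem, and in \S 5, we apply it to
finitely generated subgroups. In \S 6, we prove the Vanishing Theorem, which
makes the connection with the Coxeter diagram. In \S 7, we prove the
Intersection Theorem and the Local Quasiconvexity Theorem. In \S 8, we prove
the Distortion Theorem.

\section{Preliminaries}

Throughout, $(W,S)$ is a Coxeter system with $S$ finite and length function
$l$. Our reference for Coxeter groups is Davis \cite{Davis}. For $T\subset S$,
write $W_T=\langle T\rangle$. The set $T$ is {\it spherical} if $W_T$ is
finite. It is {\it Euclidean} if $W_T$ is virtually abelian, that is, if each
irreducible component of $T$ is spherical or affine. We count the infinite
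dihedral group as affine, and finite groups as virtually cyclic. The Euler
characteristic of $W_T$ is
$$\chi(T)=\sum_{U\subset T,\ U\ {\rm spherical}}\frac{(-1)^{|U|}}{|W_U|}.$$
It is multiplicative over components, and it is zero if $T$ has an affine
component.

The {\it nerve} $L$ is the simplicial complex of nonempty spherical subsets of
$S$. The {\it Euclidean nerve} $E$ is the complex of nonempty Euclidean
subsets. If $N$ is a complex with vertex set $S$, then $N_T$ denotes the full
subcomplex on $T$. We say that $N$ is {\it $2$-Leray} if $H_k(N_T;\Q)=0$ for
all $k\geq 2$ and all $T\subset S$.

Let $X$ be the Cayley graph of $(W,S)$, with edges $\{w,ws\}$. For a reflection
$r$, let $A_r=\{w\in W: l(rw)<l(w)\}$. We call $A_r$ and $W-A_r$ the {\it
sides} of $r$. They are interchanged by $r$. An edge joins the two sides if and
only if it is flipped by $r$, and a geodesic contains at most one such edge. A
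coset $wW_T$ that meets both sides contains a flipped edge, and so is invariant
under $r$. The left descent set $\{s\in S: w\in A_s\}$ and the right descent
set $D(w)=\{s\in S: l(ws)<l(w)\}$ of an element $w$ are spherical.

We write $b_k(P)$ for the $k$th $L^2$-Betti number of a group $P$. We say that
$T\subset S$ is {\it fibered} if a subgroup of finite index in $W_T$ maps onto
$\Z$ with finitely generated kernel.

\begin{proposition}\label{2.1}
{\rm (Haglund and Wise \cite{HW}, Agol \cite{Agol}, Kielak \cite{Kielak})}
The group $W$ has a subgroup of finite index that embeds in a right-angled
Artin group, and so $W$ is virtually residually finite rationally solvable.
Consequently $T\subset S$ is fibered if and only if $W_T$ is infinite and
$b_1(W_T)=0$.
\end{proposition}

Let $\cN$ be the group von Neumann algebra of $W$, with trace $\tau$, and let
$\cU$ be the algebra of affiliated operators. Then
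$\C W\subset\cN\subset\ell^2W\subset\cU$. The group $W$ acts on these spaces by
right multiplication, so that cohomology groups with coefficients in $\cU$ are
left $\cU$-modules.

\begin{proposition}\label{2.2}
{\rm (L\"uck \cite{Luck}, Ch.~8; Peterson and Thom \cite{PT})}
\begin{enumerate}
\item The ring $\cU$ is von Neumann regular. Thus each finitely generated
submodule of a projective $\cU$-module is a direct summand.
\item The ring $\cU$ is the left and right Ore localization of $\cN$ at its
nonzero divisors.
\item Given finitely many $a_i\in\cU$, there are projections $q_n\in\cN$
increasing to $1$ with $q_na_i\in\cN$ for all $n$ and $i$.
\item If $P$ is a subgroup of $W$, then $H^k(P;\cU)$ has dimension $b_k(P)$,
and it is zero if $b_k(P)=0$. In particular, an infinite subgroup fixes no
nonzero element of $\cU$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{2.3}
{\rm (Hruska \cite{Hruska}, Theorems 1.2, 1.4, 9.1; Osin \cite{Osin})}
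Let $G$ be a finitely generated relatively hyperbolic group, and let $H$ be a
relatively quasiconvex subgroup.
\begin{enumerate}
\item The intersection of $H$ with a relatively quasiconvex subgroup is
relatively quasiconvex.
\item The group $H$ is hyperbolic relative to finitely many subgroups
$H\cap P$, with $P$ conjugate to a peripheral subgroup. It is finitely
generated if and only if these subgroups are.
\item If $H$ is finitely generated and each $H\cap P$ is undistorted in $P$,
then $H$ is undistorted in $G$.
\end{enumerate}
\end{proposition}

\section{Elliptic Subgroups}

In \S\S 3--5, we assume that $b_1(W)>0$.

A {\it cocycle} is a map $c:W\to\cU$ such that $c(gh)=c(g)h+c(h)$. It defines a
right action $v\mapsto vg+c(g)$ of $W$ on $\cU$. A subgroup of $W$ is {\it
elliptic} if it has a fixed point in the action of every cocycle. A subset $T$
of $S$ is {\it elliptic} if $W_T$ is. Subgroups and conjugates of elliptic
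subgroups are elliptic. By Prop.~\ref{2.2}(4), every subgroup $P$ with
$b_1(P)=0$ is elliptic, and $W$ is not. Let $\cT$ be the set of maximal
elliptic subsets of $S$ that are not spherical. The fixed point argument in the
next proof is that of Peterson and Thom \cite{PT}.

\begin{lemma}\label{3.1}
Distinct members of $\cT$ have spherical intersection, and $W$ is hyperbolic
relative to $\{W_T:T\in\cT\}$.
\end{lemma}
\begin{proof}
An infinite subgroup has at most one fixed point for each cocycle. Hence two
elliptic subgroups with infinite intersection generate an elliptic subgroup.
This proves the first assertion.

By Caprace's criterion \cite{Caprace}, as corrected in its erratum, relative
hyperbolicity follows from the first assertion and two further conditions. One
is that each irreducible affine subset, and each union of two commuting
irreducible nonspherical subsets, lies in a member of $\cT$. This holds because
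such a set generates a group with $b_1=0$. The other is that if $J\subset
T\in\cT$ is irreducible and nonspherical, and $s\in S$ centralizes $W_J$, then
$s\in T$. For each cocycle, such an $s$ fixes the unique fixed point of $W_J$,
which is the fixed point of $W_T$. Hence $T\cup\{s\}$ is elliptic and $s\in T$.
\end{proof}

A {\it peripheral coset} is a coset $wW_T$ with $T\in\cT$. Let $Z$ be the
compactification of $W$ by its Bowditch boundary. It is a compact metrizable
space in which $W$ is open, discrete, and dense, and the left action of $W$ on
itself extends to $Z$. Fix a metric $\delta$ on $Z$. Diameters are always
measured with $\delta$, and the diameter of a subgraph of $X$ is that of its
vertex set. We use the following general facts about relatively hyperbolic
groups.

\begin{proposition}\label{3.2}
{\rm (Bowditch \cite{Bowditch}, Tukia \cite{Tukia}, Gerasimov \cite{Ger},
Gerasimov and Potyagailo \cite{GP1}, \cite{GP2})}
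\begin{enumerate}
\item Each sequence of distinct elements of $W$ has a subsequence $g_n$ for
which there are $\xi,\zeta\in Z-W$ such that $g_n\to\xi$ uniformly on compact
subsets of $Z-\{\zeta\}$.
\item There is an $\ve_0>0$ such that for any distinct $a,b\in Z$ some $y\in W$
satisfies $\delta(y^{-1}a,y^{-1}b)>\ve_0$.
\item For each $\ve>0$, some finite subset of $W$ meets every geodesic of $X$
of diameter at least $\ve$.
\item A peripheral coset $wW_T$ has just one accumulation point $p$, and
distinct peripheral cosets have distinct accumulation points. The stabilizer of
$p$ is $wW_Tw^{-1}$, and it acts properly and cocompactly on $Z-\{p\}$. All
other points of $Z$ have virtually cyclic stabilizers.
\item If the two ends of a bi-infinite geodesic of $X$ converge to the same
point, then the geodesic lies in a bounded neighborhood of a peripheral coset
that accumulates at this point.
\item A finitely generated subgroup $H$ with limit set $\Lambda H$ is
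relatively quasiconvex if, for each $\ve>0$, only finitely many cosets $gH$
satisfy $\diam(g\Lambda H)>\ve$.
\end{enumerate}
\end{proposition}

We regard each peripheral coset also as a point of $Z$, namely its accumulation
point. Let $\Gamma$ be the graph obtained from $X$ by adding a vertex for each
peripheral coset and joining it to every element of the coset. The vertex set
$V$ of $\Gamma$ is a subset of $Z$.

\begin{lemma}\label{3.3}
{\rm (1)} For each $\ve>0$, only finitely many edges of $\Gamma$ have diameter
at least $\ve$.
{\rm (2)} If geodesics of $X$ from $a_n$ to $b_n$ converge to a bi-infinite
geodesic $\gamma$, then the ends of $\gamma$ converge in $Z$, and their limits
are $\lim a_n$ and $\lim b_n$.
\end{lemma}
\begin{proof}
For edges of $X$, statement (1) follows from Prop.~\ref{3.2}(3). Let $w$ lie in
a peripheral coset $R$, with $\delta(w,R)\geq\ve$. As descent sets are
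spherical, there is a ray in $R$ starting at $w$ along which $l$ increases.
This ray is geodesic and converges to $R$, so it meets a finite set that
depends only on $\ve$. This bounds $l(w)$. For (2), the parts of the geodesics
that lie far from a fixed vertex of $\gamma$ have uniformly small diameter by
Prop.~\ref{3.2}(3).
\end{proof}

\begin{lemma}\label{3.4}
For $s\in S$, let $\overline A_s$ be the closure of $A_s$ in $Z$.
{\rm (1)} A peripheral coset that meets $A_s$ is a point of $\overline A_s$.
{\rm (2)} If $J\subset S$ and $\bigcap_{s\in J}\overline A_s\neq\emptyset$,
then $J$ is elliptic.
\end{lemma}
\begin{proof}
A peripheral coset that meets $A_s$ is contained in $A_s$ or is invariant under
$s$. In either case it has infinitely many elements in $A_s$. This proves (1).

We claim that $s$ fixes every point $\xi$ that lies in the closures of both of
its sides. It suffices to find edges flipped by $s$ that converge to $\xi$.
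Choose $a_n\in A_s$ and $b_n\in W-A_s$ converging to $\xi$. A geodesic
$\gamma_n$ from $a_n$ to $b_n$ contains a flipped edge $e_n$. Suppose that no
subsequence of $e_n$ converges to $\xi$. By Prop.~\ref{3.2}(3), the parts of
$\gamma_n$ before and after $e_n$ both meet a fixed finite set. Hence there are
only finitely many different $e_n$, and a subsequence of $\gamma_n$ converges
to a bi-infinite geodesic $\gamma$ containing a flipped edge. Both ends of
$\gamma$ converge to $\xi$. By Prop.~\ref{3.2}(5), the point $\xi$ is a
peripheral coset $R$, and $\gamma$ stays a bounded distance from $R$. If $R$
meets both sides of $s$, then $s\xi=\xi$. Otherwise the half of $\gamma$ on the
side opposite to $R$ stays a bounded distance from the flipped edges, and we
obtain flipped edges converging to $\xi$. The claim follows.

Now let $\xi\in\bigcap_{s\in J}\overline A_s$ and $J_0=\{s\in J:s\xi=\xi\}$. By
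the claim, all elements of $W$ near $\xi$ lie in $A_s$ for each $s\in J-J_0$.
Suppose that $W_{J_0}$ is finite. If $w$ is close enough to $\xi$, then so is
all of $W_{J_0}w$, and the left descent set of the longest element of
$W_{J_0}w$ contains $J$. Hence $J$ is spherical.

Suppose that $W_{J_0}$ is infinite. It is elliptic by Prop.~\ref{3.2}(4), so
$J_0\subset T$ for some $T\in\cT$. As $W_T$ acts properly off its accumulation
point, this point is $\xi$. Hence $W_T$ meets $A_s$ for each $s\in J-J_0$, and
so $J\subset T$.
\end{proof}

\section{The Separation Theorem}

A function $f:V\to\C$ is a {\it Dirichlet function} if its coboundary $df$ is
square summable over the edges of $\Gamma$. The formulas
$$c(g)(w)=f(w)-f(wg^{-1}),\qquad v_T(w)=f(w)-f(wW_T)$$
then define a cocycle $c$ with values in $\ell^2W$ and, for each $T\in\cT$, a
fixed point $v_T\in\ell^2W$ of $W_T$. Conversely, any such $c$ and $v_T$ come
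from a Dirichlet function, unique up to an additive constant; on $W$ we may
take $f(g)=c(g)(g)$. Left multiplication of $c$ and the $v_T$ therefore defines
an action of $\cN$ on the coboundaries of Dirichlet functions. It extends the
action of $W$ by translation.

\begin{lemma}\label{4.1}
Let $r_1,\ldots,r_k$ be reflections that generate a subgroup which is not
elliptic. Then there are real Dirichlet functions $u_1,\ldots,u_k$ such that
$r_iu_i=-u_i$ for each $i$ and $u_1+\cdots+u_k=1$.
\end{lemma}
\begin{proof}
Let $c$ be a cocycle for which $r_1,\ldots,r_k$ have no common fixed point. For
$T\in\cT$, let $v_T$ be the fixed point of $W_T$. Put $q_i=(1-r_i)/2$. As
$c(r_i)r_i=-c(r_i)$, the tuple $(c(r_1),\ldots,c(r_k))$ lies in the projective
module $\bigoplus_i\cU q_i$. It does not lie in the submodule generated by
$(q_1,\ldots,q_k)$, for if $c(r_i)=vq_i$ for all $i$, then $v/2$ is a common
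fixed point. By Prop.~\ref{2.2}(1), some homomorphism to $\cU$ kills the second
tuple and not the first. Thus there are $a_i\in q_i\cU$ with
$$\sum_i a_i=0\qquad\hbox{and}\qquad y=\sum_i c(r_i)a_i\neq 0.$$
By Prop.~\ref{2.2}(2), we may multiply $c$ and the $v_T$ on the left by a unit,
and the $a_i$ on the right by a unit, so that all $c(s)$, $v_T$, and $a_i$ lie
in $\cN$. After multiplying the $a_i$ on the right by $2y^*/\tau(yy^*)$, we may
also assume that $\tau(y)=2$.

Let $f$ be a Dirichlet function belonging to $c$, and choose $u_i$ with
$du_i=a_i\,df$. As $r_ia_i=-a_i$, the function $u_i+r_iu_i$ is constant. Add a
constant to $u_i$ so that $r_iu_i=-u_i$. The function $\sum u_i$ is constant,
since $\sum a_i=0$. Its value is
$$\sum_i u_i(1)=\frac12\sum_i\big(u_i(1)-u_i(r_i)\big)
=\frac12\sum_i\tau(a_ic(r_i))=\frac{\tau(y)}2=1.$$
Finally, replace each $u_i$ by its real part.
\end{proof}

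A {\it weight} is a nonnegative square summable function $\rho$ on the edges of
$\Gamma$. The {\it $\rho$-length} of a path is the sum of $\rho$ over its
edges.

\begin{lemma}\label{4.2}
Let $\gamma$ be a geodesic segment of $X$ whose set of edge labels $T$ is not
elliptic. There is a weight $\rho$ with the following property. If a geodesic
of $X$ from $a$ to $b$ contains $\gamma$, then every path in $\Gamma$ from $a$
to $b$ has $\rho$-length at least $1$.
\end{lemma}
\begin{proof}
Let $\gamma$ start at $x$ and have labels $s_1,\ldots,s_k$. Its $i$th edge is
flipped by $r_i=xs_1\cdots s_{i-1}s_is_{i-1}\cdots s_1x^{-1}$. These
reflections generate $xW_Tx^{-1}$. Take $u_i$ from Lemma~\ref{4.1}, and let
$\rho=\sum|du_i|$. The vertices $a$ and $b$ are on opposite sides of $r_i$.
Hence a path from $a$ to $b$ contains an edge flipped by $r_i$ or passes
through a peripheral coset fixed by $r_i$. Therefore $u_i$ vanishes or changes
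sign on the path, and $|u_i(a)|$ is at most the sum of $|du_i|$ along the path.
The lemma follows, since $\sum u_i(a)=1$.
\end{proof}

\begin{theorem}\label{4.3}
{\rm (The Separation Theorem)}
Suppose $b_1(W)>0$, and let $Z_0$ and $Z_1$ be disjoint closed subsets of $Z$.
Then there is a Dirichlet function $f:V\to[0,1]$ that is $0$ on $V\cap Z_0$ and
$1$ on $V\cap Z_1$.
\end{theorem}
\begin{proof}
We may assume that both sets are nonempty. Choose disjoint closed neighborhoods
$Z_0'$ and $Z_1'$. We claim that there is a finite set $F\subset W$ such that
every geodesic of $X$ from $Z_0'$ to $Z_1'$ either has an endpoint in $F$ or
contains a segment in $F$ whose set of labels is not elliptic.

Otherwise, for each $n$ choose a geodesic from $a_n\in Z_0'$ to $b_n\in Z_1'$
for which this fails with $F=\{w:l(w)\leq n\}$. These geodesics meet a fixed
finite set by Prop.~\ref{3.2}(3), and so a subsequence converges to a
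bi-infinite geodesic $\gamma$. The set of labels of $\gamma$ is elliptic and is
not spherical. Hence $\gamma$ lies in a peripheral coset $R$. Then $a_n$ and
$b_n$ both converge to $R$ by Lemma~\ref{3.3}(2), which is a contradiction.

Let $\rho$ be the sum of the weights given by Lemma~\ref{4.2} for the finitely
many such segments in $F$, plus the characteristic function of the finitely
many edges of $\Gamma$ that meet $F$. Every path from $W\cap Z_0'$ to
$W\cap Z_1'$ has $\rho$-length at least $1$. Let $f(v)$ be the smaller of $1$
and the $\rho$-distance from $v$ to $W\cap Z_0'$. Then $|df|\leq\rho$, and
$f=i$ on $W\cap Z_i'$ for $i=0,1$. A peripheral coset $R\in Z_i$ has infinitely
many neighbors in $W\cap Z_i'$. As $df$ is square summable, $f(R)=i$.
\end{proof}

Ellipticity was defined with cocycles on all of $W$. We now give an intrinsic
description of the members of $\cT$.

\begin{proposition}\label{4.4}
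The members of $\cT$ are the maximal fibered subsets of $S$.
\end{proposition}
\begin{proof}
Fibered subsets are elliptic and nonspherical. It therefore suffices to show
that $b_1(P)=0$ when $P=W_T$ with $T\in\cT$. Let $p$ be the accumulation point
of $P$. By Prop.~\ref{3.2}(4) and Theorem~\ref{4.3}, there is a function
$\psi_0:W\to[0,1]$ such that $d\psi_0$ is square summable on $X$, the support
of $\psi_0$ is relatively compact in $Z-\{p\}$, and
$\sum_{g\in P}g\psi_0\geq1$. The $1$-neighborhood of the support in $X$ is also
relatively compact in $Z-\{p\}$ by Lemma~\ref{3.3}(1). Hence there is a finite
set $F\subset P$ such that $g^{-1}h\in F$ whenever some edge of $X$ meets the
supports of both $g\psi_0$ and $h\psi_0$.

Put $\psi=\psi_0/\sum_{g\in P}g\psi_0$. On the edges that meet the support of
$\psi_0$, the denominator equals $\sum_{g\in F}g\psi_0$. Hence $d\psi$ is
square summable. Also $\sum_{g\in P}g\psi=1$.

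Every cocycle $P\to\ell^2P$ has the form $g\mapsto f-fg$ for some $f:P\to\C$,
where $(fg)(w)=f(wg^{-1})$. The function $o(g)=\max_{h\in F}|f(g)-f(gh)|$ is in
$\ell^2P$. Define $\tilde f=\sum_{g\in P}f(g)\,g\psi$ on $W$. If an edge $e$
meets the support of $h\psi$, then
$$d\tilde f(e)=\sum_{g\in P}\big(f(g)-f(h)\big)\,d(g\psi)(e).$$
There are at most $|F|$ nonzero terms, and $|f(g)-f(h)|\leq o(g)$ in each of
them. Therefore $\|d\tilde f\|^2\leq|F|\,\|o\|^2\|d\psi\|^2$, and
$c(g)=\tilde f-\tilde fg$ is a cocycle on $W$ with values in $\ell^2W$.

As $P$ is elliptic, there is a $v\in\cU$ with $c(g)=v-vg$ for all $g\in P$.
Multiplying by projections as in Prop.~\ref{2.2}(3), we see that $c|_P$ is an
$\ell^2$-limit of coboundaries of elements of $\ell^2W$. Now restrict all
functions from $W$ to $P$. For $h\in P$, we have
$$\tilde f(h)-f(h)=\sum_{g\in P}\psi(g^{-1})\big(f(hg)-f(h)\big),$$
and $\psi$ has finite support in $P$. Hence $\tilde f|_P-f\in\ell^2P$, and the
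cocycle $g\mapsto f-fg$ is a limit of coboundaries of elements of $\ell^2P$.
Thus $b_1(P)=0$.
\end{proof}

\section{Finitely Generated Subgroups}

Finite chains in $X$ are given the $\ell^2$-norm. We write $[1]$ for the
$0$-chain of the identity vertex.

\begin{lemma}\label{5.1}
For each $\ve>0$ there is a constant $C$ with the following property. If
$\gamma$ is a finite path in $X$ of diameter at least $\ve$, then there is a
finite $1$-chain $\theta$ in $X$ with $\|\theta\|\leq C$ and
$\partial\theta=\mu-[1]$, where $\mu$ is a probability measure on the vertices
of $\gamma$.
\end{lemma}
\begin{proof}
We may assume that $\ve\leq\ve_0$. Say that $A\subset Z$ is {\it large at}
$y\in W$ if $\diam(y^{-1}A)\geq\ve$. There is an $\eta$ with $0<\eta<\ve/8$
such that $\delta(y,A)<\ve/4$ whenever $A$ is large at $y$ and
$\diam A\leq4\eta$. Otherwise there are sets $A_n$, shrinking to a point $a$,
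with $A_n$ large at $y_n$ and $\delta(y_n,A_n)\geq\ve/4$. By continuity, $y_n$
has no constant subsequence. Apply Prop.~\ref{3.2}(1) to $y_n^{-1}$. As
$y_n^{-1}y_n=1\neq\xi$, we have $y_n\to\zeta$. Hence $a\neq\zeta$, and
$\diam(y_n^{-1}A_n)\to0$, which is a contradiction.

By Prop.~\ref{3.2}(2) and compactness, there is a finite set $F\subset W$ such
that every pair of points at distance at least $\eta$ is large at some element
of $F$. Enlarge $F$ to contain the endpoints of all edges of $X$ of diameter at
least $\eta$.

Suppose that a path $\gamma'$ is large at $x$ and misses $xF$. Choose two
vertices of $x^{-1}\gamma'$ at distance at least $\ve$. From each, follow
$x^{-1}\gamma'$ toward the other until the distance from the starting point
first reaches $\eta$. The resulting subpaths stay within $2\eta$ of their
starting points, so they are more than $\ve/2$ apart. Translating back, we
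obtain two proper subpaths of $\gamma'$, each large at an element of $xF$, such
that there is no element of $W$ at which both are large.

Build a finite binary tree with root $(\gamma,1)$ as follows. A node
$(\gamma',x)$ is a leaf if $\gamma'$ meets $xF$. Otherwise its children are the
two subpaths just described, each paired with an element of $xF$ at which it is
large. A path is large wherever one of its subpaths is large. Hence distinct
nodes of the same depth have distinct second coordinates.

For each node $(\gamma',x)$ of depth $n$, send mass $2^{-n}$ from $x$ along
geodesics of $X$. Send half to the second coordinate of each child, or, if the
node is a leaf, send all of it to a vertex of $\gamma'$ in $xF$. Let $\theta_n$
be the sum of the chains so obtained at depth $n$. It is a sum of at most $2^n$
chains with coefficients bounded by $2^{-n}$, supported in balls of $X$ with a
fixed radius and distinct centers. Hence $\|\theta_n\|\leq C'2^{-n/2}$, where
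$C'$ depends only on $F$. The chain $\theta=\sum\theta_n$ is as required.
\end{proof}

Linton \cite{Linton} proved a counterpart of the next proposition for mapping
tori of free groups. Our proof is a dimension count in the manner of the
Ahlfors finiteness theorem.

\begin{proposition}\label{5.2}
If $b_1(W)>0$, then every finitely generated subgroup $H$ of $W$ is quasiconvex
relative to $\{W_T:T\in\cT\}$.
\end{proposition}
\begin{proof}
Let $Y$ be a connected $H$-invariant subgraph of $X$ that contains $H$ and has
a finite number $m$ of $H$-orbits of edges. Fix $\ve>0$. The limit set of $H$
lies in the closure of $Y$. By Prop.~\ref{3.2}(6), it suffices to show that the
elements $x$ with $\diam(x^{-1}Y)>\ve$ lie in finitely many cosets $Hx$. If
$x^{-1}Y$ contains an edge of diameter at least $\ve/16$, then $x$ is a bounded
distance from $Y$ in $X$. This accounts for finitely many cosets, which we
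discard.

Fix a finite $(\ve/8)$-net in $Z$. For each remaining $x$, the graph $x^{-1}Y$
has two vertices more than $\ve$ apart, and within $\ve/8$ of each of them it
contains a path of diameter at least $\ve/16$. These two paths lie in disjoint
closed balls of radius $\ve/4$ centered at points of the net. For each ordered
pair of disjoint balls of this kind, choose a separating function by
Theorem~\ref{4.3}. This gives a finite list of Dirichlet functions. Apply
Lemma~\ref{5.1} to the two paths, subtract the two chains, and translate by
$x$. We obtain a finite chain $\theta_x$ and a function $f$ in the list with
$$\|\theta_x\|\leq C,\qquad {\rm supp}\,\partial\theta_x\subset Y,\qquad
\langle x\,df,\theta_x\rangle=1,$$
where $C$ is independent of $x$.

Suppose that $x_1,\ldots,x_n$ lie in distinct cosets and have the same function
$f$. We must bound $n$. Let $c$ be the cocycle of $f$. By Prop.~\ref{2.2}(3),
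there is a projection $q\in\cN$ such that $qc(s)\in\cN$ for all $s\in S$ and
$\omega=q\,df$ satisfies $\|\omega-df\|\leq1/(2C)$. Then
$|\langle x_i\omega,\theta_{x_i}\rangle|\geq1/2$. As the $qc(s)$ are bounded
operators, the map $\theta\mapsto(\langle x\omega,\theta\rangle)_{x\in W}$ is
bounded from the square summable $1$-chains of $X$ to $\ell^2W$. Let $\kappa$
be its norm, which does not depend on the $x_i$. Keeping only the coordinates
in $Hx_1\cup\cdots\cup Hx_n$ gives an $H$-equivariant map $\Phi$, of norm at
most $\kappa$, into $(\ell^2H)^n$.

Let $M$ be the closure of the image under $\Phi$ of the square summable
$1$-chains of $Y$. Its von Neumann dimension over $H$ is at most $m$. As $Y$ is
connected, $\theta_{x_i}$ has the same boundary as a finite chain in $Y$. As
each $x\omega$ is a coboundary, $\Phi(\theta_{x_i})\in M$. Let $\pi$ be the
orthogonal projection onto $M$, and regard $x_i$ as a basis vector of
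$(\ell^2H)^n$. Then
$$\frac12\leq|\langle\Phi(\theta_{x_i}),x_i\rangle|
=|\langle\Phi(\theta_{x_i}),\pi x_i\rangle|\leq\kappa C\|\pi x_i\|.$$
Therefore $m\geq\dim_HM=\sum_i\|\pi x_i\|^2\geq n/(2\kappa C)^2$.
\end{proof}

\section{The Vanishing Theorem}

We begin with a construction in which $W$ is only assumed to be infinite. A
family $\cS$ of fibered subsets of $S$ is {\it isolated} if distinct members
have spherical intersection. Let $N=N(\cS)$ be the complex of nonempty subsets
of $S$ that are spherical or lie in a member of $\cS$. Let $Q$ be the poset of
all spherical subsets, including $\emptyset$, and all members of $\cS$. Its
order complex $K$ is a cone. For $J\subset S$, let $K^J$ be the subcomplex
spanned by the sets that meet $J$. Each simplex of $N$ lies in a least element
of $Q$. By Quillen's fiber lemma, $T\mapsto T\cap J$ is therefore a homotopy
equivalence from $K^J$ to the barycentric subdivision of $N_J$.

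Let $\Sigma$ be the order complex of the poset of cosets $wW_T$ with $T\in Q$.
Then $K$ is a strict fundamental domain for the action of $W$ on $\Sigma$. The
stabilizer $W_\sigma$ of a simplex $\sigma$ of $K$ is generated by the least
vertex of $\sigma$. It is finite unless $\sigma$ is a single vertex belonging
to $\cS$. If the translates $wK$ are added in order of length, then each $wK$
with $w\neq1$ is attached along $wK^{D(w)}$. This subcomplex is contractible,
since $N_{D(w)}$ is a simplex. Hence $\Sigma$ is contractible.

For a right $\C W$-module $M$, let $C^*(M)$ be the complex of equivariant
cochains of $\Sigma$. Thus $C^j(M)=\bigoplus M^{W_\sigma}$, summed over the
$j$-simplices of $K$. For $j\geq1$, the spaces $C^j(\C W)$ and $C^j(\ell^2W)$
consist of the finitely supported and the square summable $j$-cochains of
$\Sigma$. For spherical $D$, put $\hat D=\sum_{u\in W_D}u$. If $\alpha$ is a
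cochain of the pair $(K,K^{S-D})$, then $\sigma\mapsto\alpha(\sigma)\hat D$ is
an element $\hat D\otimes\alpha$ of $C^*(\C W)$.

\begin{lemma}\label{6.1}
Let $W$ be infinite, and let $\cS$ be an isolated family such that $N(\cS)$ is
$2$-Leray. Write $H^j=H^j(C^*(\cU))$. Then
\begin{enumerate}
\item $H^j=0$ for $j\neq1,2$, and $H^2$ is generated over $\cU$ by the classes
$\hat D\otimes\alpha$, with $D$ spherical and $\alpha$ a $2$-cocycle of
$(K,K^{S-D})$,
\item $b_1(W)=\sum_{T\in\cS}\chi(T)-\chi(S)+\dim H^2$,
\item if all members of $\cS$ are Euclidean, then $b_j(W)=\dim H^j$ for all
$j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the decomposition of Davis, Dymara, Januszkiewicz, and Okun \cite{DDJO}.
The element $w$ is the unique longest term of $w\widehat{D(w)}$. By induction
on length, the elements $w\widehat{D(w)}$ with $T\subset D(w)$ form a basis of
$(\C W)^{W_T}$ for every $T\subset S$. Therefore, as a complex of vector
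spaces,
$$C^*(\C W)=\bigoplus_{w\in W}w\widehat{D(w)}\otimes C^*(K,K^{S-D(w)}).$$
Now $H^{k+1}(K,K^J)\cong H^k(N_J)$ for $k\geq1$. Hence $C^*(\C W)$ is exact in
degrees at least $3$. It is a bounded complex of projective left
$\C W$-modules, so it is the direct sum of a contractible complex and a complex
in degrees $0,1,2$. Also $C^*(\cU)=\cU\otimes_{\C W}C^*(\C W)$, since an
infinite subgroup fixes no nonzero element of $\C W$ or $\cU$. Finally
$H^0=\cU^W=0$. This proves (1).

The spectral sequence of the action on $\Sigma$ has
$E_1^{pq}=\bigoplus H^q(W_\sigma;\cU)$ and converges to $H^*(W;\cU)$. The row
$q=1$ is zero by Props.~\ref{2.1} and \ref{2.2}, so $b_1(W)=\dim H^1$. Under
the hypothesis of (3), all rows with $q>0$ are zero, and (3) follows. By
\cite{Brown}, \S IX.7, we have
$\chi(S)=\sum_{\sigma\subset K}(-1)^{\dim\sigma}\chi(W_\sigma)$. Hence
$$\dim H^2-\dim H^1=\sum_j(-1)^j\dim C^j(\cU)=\chi(S)-\sum_{T\in\cS}\chi(T),$$
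which gives (2).
\end{proof}

For the rest of this section, assume that $b_1(W)>0$ and take $\cS=\cT$. This
is an isolated family by Lemma~\ref{3.1} and Prop.~\ref{4.4}. The simplices of
$N$ are the nonempty elliptic subsets. For $J\subset S$, let $\Sigma^J$ be the
union of the $wK$ with $w\in\bigcup_{s\in J}A_s$. As $W_T$ meets $A_s$ exactly
when $s\in T$, we have $K\cap\Sigma^J=K^J$.

\begin{lemma}\label{6.2}
If $k\geq1$, then every class in $H^k(K^J;\C)$ is represented by the
restriction of a cocycle $\beta$ on $\Sigma^J$ with
$\sum_\sigma|\beta(\sigma)|^{2/k}<\infty$.
\end{lemma}
\begin{proof}
For a vertex $R$ of $\Sigma$, define $\iota(R)\in V$ to be $R$ itself if the
coset $R$ is peripheral, and the longest element of $R$ if $R$ is finite. If
$R$ meets $A_s$, then $\iota(R)\in\overline A_s$. For peripheral $R$ this is
Lemma~\ref{3.4}(1). For finite $R$ it holds because each element of $R$ lies on
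a geodesic from $1$ to $\iota(R)$.

The images under $\iota$ of the endpoints of each edge of $\Sigma$ can be
joined by a path in $\Gamma$, in such a way that the paths have bounded length
and each edge of $\Gamma$ is used a bounded number of times. Each edge of
$\Sigma$ lies in a bounded number of simplices. It follows that if $f$ is a
Dirichlet function, then $d(f\circ\iota)$ is square summable on $\Sigma$.

By Lemma~\ref{3.4}(2) and compactness, there is an $\eta>0$ such that
$\{s:\delta(z,\overline A_s)\leq2\eta\}$ is elliptic for every $z\in Z$. Call a
simplex of $\Sigma$ {\it exceptional} if the image of its vertex set under
$\iota$ has diameter greater than $\eta$. By Lemma~\ref{3.3}(1), the images of
the vertices of exceptional simplices form a finite set $F$. By the Separation
Theorem, there is a Dirichlet function $\varphi_s:V\to[0,1]$ that is $1$ on
$\overline A_s$, is $0$ at distance at least $\eta$ from $\overline A_s$, and
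is $0$ on $F-\overline A_s$.

For a simplex $\sigma$ of $\Sigma^J$, let $U(\sigma)$ be the set of $s\in J$
such that $\varphi_s(\iota(R))>0$ for some vertex $R$ of $\sigma$. We claim
that $U(\sigma)$ is elliptic. If $\sigma$ is not exceptional, this follows from
the choice of $\eta$. Let $\sigma$ be exceptional, with greatest vertex $R'$,
and let $s\in U(\sigma)$. Then $\iota(R)\in\overline A_s$ for some vertex $R$
of $\sigma$. If $R\neq R'$, then $R$ is finite and meets $A_s$, and so $R'$
meets $A_s$. Thus $\iota(R')\in\overline A_s$ for all $s\in U(\sigma)$, and the
claim follows from Lemma~\ref{3.4}(2).

Each vertex $R$ of $\Sigma^J$ meets some $A_s$ with $s\in J$, and so
$\sum_{s\in J}\varphi_s(\iota(R))\geq1$. Let $\lambda(R)\in\R^J$ be the vector
$(\varphi_s(\iota(R)))_{s\in J}$ divided by this sum. Then $d\lambda$ is square
summable. As the coordinates of $\lambda(R)$ add up to $1$, the formula
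$$(R_0,\ldots,R_j)\mapsto\lambda(R_0)\wedge\cdots\wedge\lambda(R_j)$$
defines an augmentation preserving chain map from $\Sigma^J$ to the oriented
chain complex of $N_J$. It is carried by the simplices $U(\sigma)$. On $K^J$,
the same simplices carry the homotopy equivalence $T\mapsto T\cap J$. By the
acyclic carrier theorem, every class in $H^k(K^J;\C)$ is represented by the
restriction of the pullback $\beta$ of a cocycle of $N_J$. Finally, there is a
constant $C$ such that
$$|\beta(R_0,\ldots,R_k)|\leq C\prod_{i=1}^k|\lambda(R_i)-\lambda(R_0)|.$$
By the inequality of arithmetic and geometric means, $|\beta|^{2/k}$ is
summable.
\end{proof}

\begin{theorem}\label{6.3}
{\rm (The Vanishing Theorem)}
Suppose $b_1(W)>0$, and let $\cT$ be the family of maximal fibered subsets of
$S$. Then $\cT$ is isolated, $N(\cT)$ is $2$-Leray, and $H^j(C^*(\cU))=0$ for
$j\geq2$. Consequently $\chi(S)<\sum_{T\in\cT}\chi(T)$.
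\end{theorem}
\begin{proof}
Let $k\geq2$ and $J\subset S$. Represent a class in $H^k(K^J;\C)$ by $\beta$ as
in Lemma~\ref{6.2}. Then $\beta$ is absolutely summable. A $k$-simplex $\sigma$
of $K^J$ has finite stabilizer, and so the series
$\sum_{w\in W_J}(-1)^{l(w)}\beta(w\sigma)$ converges absolutely. Its sum is
zero, since some $s\in J$ fixes $\sigma$, and the terms for $w$ and $ws$
cancel. Hence every $k$-cycle $z$ of $K^J$ satisfies
$$\sum_{w\in W_J}(-1)^{l(w)}\beta(wz)=0.$$
If $1\neq w\in W_J$, then $wz$ bounds in $wK\subset\Sigma^J$, and so
$\beta(wz)=0$. Therefore $\beta(z)=0$. Thus $H^k(K^J;\C)=0$, and $N$ is
$2$-Leray.

Next let $D$ be spherical, put $J=S-D$, and consider a class in $H^2(K,K^J)$.
It is the image of a class in $H^1(K^J)$, which we represent by a square
summable cocycle $\beta$ on $\Sigma^J$. Let $\Omega$ be the union of the $wK$
such that $w$ has no left descent in $D$. This is a strict fundamental domain
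for $W_D$. Indeed, if $x$ is the shortest element of a double coset $W_DxW_T$,
then the elements of the double coset with no left descent in $D$ all lie in
$xW_T$. Hence there is a $W_D$-invariant simplicial retraction
$\Sigma\to\Omega$ that is at most $|W_D|$ to one.

Let $\Omega'$ be the union of the $wK$ in $\Omega$ with $w\neq1$. Then
$\Omega'\subset\Sigma^J$ and $K\cap\Omega'=K^J$. Extend $\beta|_{\Omega'}$ by
zero to $\Omega$. The coboundary of this extension vanishes on $\Omega'$, and
on $K$ it is a cocycle $\alpha$ representing the given class in $H^2(K,K^J)$.
Pulling back to $\Sigma$, we see that $\hat D\otimes\alpha$ is the coboundary
of an element of $C^1(\ell^2W)\subset C^1(\cU)$. By Lemma~\ref{6.1}(1), we have
$H^j(C^*(\cU))=0$ for all $j\geq2$. The inequality now follows from
Lemma~\ref{6.1}(2).
\end{proof}

\section{The Local Quasiconvexity Theorem}

From here on, there is no assumption on $b_1(W)$.

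\begin{lemma}\label{7.1}
Suppose that $\chi(U)<0$ for every subset $U$ of $T$ that is not Euclidean.
Then the maximal nonspherical Euclidean subsets of $T$ form an isolated family.
\end{lemma}
\begin{proof}
These subsets are fibered. Suppose that two of them, $T_1\neq T_2$, have
nonspherical intersection. A minimal nonspherical subset of $T_1\cap T_2$ is an
affine component of both $T_1$ and $T_2$, since the proper subsets of an
irreducible affine set are spherical. It is therefore a component of
$T_1\cup T_2$, and so $\chi(T_1\cup T_2)=0$. But $T_1\cup T_2$ is not Euclidean
by maximality.
\end{proof}

\begin{theorem}\label{7.2}
{\rm (The Intersection Theorem)}
For a Coxeter system $(W,S)$ of finite rank, the following conditions are
equivalent:
\begin{enumerate}
\item The group $W$ has the Howson property.
\item Every fibered subset of $S$ is Euclidean.
\item If $T\subset S$ is not Euclidean, then $\chi(T)<0$ and $H_k(E_T;\Q)=0$
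for all $k\geq2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $T$ is fibered and is not Euclidean. By Prop.~\ref{2.1}, the group
$W_T$ has a subgroup $G$ of finite index that embeds in a right-angled Artin
group and has an epimorphism $\phi:G\to\Z$ with finitely generated kernel. The
elements outside the kernel generate $G$, and $G$ is not abelian. Hence there
are noncommuting $a,b\in G$ with $\phi(a)\neq0$. Two noncommuting elements of a
right-angled Artin group generate a free group, by Baudisch \cite{Baudisch}.
The group $\langle a,b\rangle\cap\ker\phi$ is a nontrivial normal subgroup of
infinite index in this free group, and so it is not finitely generated. Thus
(1) implies (2).

Assume (2). If $W$ is virtually abelian, then (1) is clear. Otherwise
$b_1(W)>0$, and the peripheral subgroups are virtually abelian by
Prop.~\ref{4.4}. All their subgroups are finitely generated, and so (1) follows
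from Props.~\ref{5.2} and \ref{2.3}.

Still assuming (2), let $T$ be a subset that is not Euclidean. Then
$b_1(W_T)>0$, and the fibered subsets of $T$ are its nonspherical Euclidean
subsets. These have Euler characteristic zero. By the Vanishing Theorem for
$(W_T,T)$, the complex $E_T$ is $2$-Leray and $\chi(T)<0$. Thus (2) implies
(3).

Finally, assume (3), and let $T$ be a subset that is not Euclidean. The complex
associated with the isolated family of Lemma~\ref{7.1} is $E_T$. It is
$2$-Leray by (3), since $E_J$ is a simplex when $J$ is nonempty and Euclidean.
By Lemma~\ref{6.1}(2), we have $b_1(W_T)\geq-\chi(T)>0$. Hence $T$ is not
fibered, and (2) holds.
\end{proof}

\begin{theorem}\label{7.3}
{\rm (The Local Quasiconvexity Theorem)}
For a Coxeter system $(W,S)$ of finite rank, the following conditions are
equivalent:
\begin{enumerate}
\item The group $W$ is locally quasiconvex.
\item Every fibered subset of $S$ generates a virtually cyclic group.
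\item If $T\subset S$ and $W_T$ is not virtually cyclic, then $\chi(T)<0$ and
$H_k(L_T;\Q)=0$ for all $k\geq2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Each of the three conditions implies that every Euclidean subset generates a
virtually cyclic group, and so we assume this. Then (2) is condition (2) of
Theorem~\ref{7.2}, and the requirements on $\chi$ in the two theorems agree.
Suppose that these requirements hold. By Lemma~\ref{7.1}, the complex $E_T$ is
obtained from $L_T$ by attaching, for each maximal nonspherical Euclidean
subset $U$ of $T$, the simplex on $U$ along $L_U$. The complex $L_U$ is the
join of a pair of points with a possibly empty simplex. Hence $H_k(E_T,L_T)=0$
and $H_k(L_T)\cong H_k(E_T)$ for all $k\geq2$. Thus (2) and (3) are equivalent
by Theorem~\ref{7.2}.

The intersection of two quasiconvex subgroups is finitely generated, by Short
\cite{Short}. Hence (1) implies (2) by Theorem~\ref{7.2}.

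Assume (2). We may suppose that $W$ is not virtually cyclic, so that
$b_1(W)>0$. By Lemma~\ref{3.1} and Prop.~\ref{4.4}, the group $W$ is hyperbolic
relative to virtually cyclic subgroups, and so it is word hyperbolic
\cite{Osin}. By Props.~\ref{5.2} and \ref{2.3}, every finitely generated
subgroup is undistorted, and is therefore quasiconvex.
\end{proof}

Let $m(s,t)$ be the order of $st$. The hypothesis of the next theorem holds for
all right-angled systems.

\begin{theorem}\label{7.4}
Suppose that every subset of $S$ on which $m$ is finite is Euclidean. Then $W$
has the Howson property if and only if $\chi(T)<0$ whenever $W_T$ is not
virtually abelian, and $W$ is locally quasiconvex if and only if $\chi(T)<0$
whenever $W_T$ is not virtually cyclic.
\end{theorem}
\begin{proof}
By Theorems~\ref{7.2} and \ref{7.3}, it suffices to show that if $T$ is minimal
among the fibered subsets that are not Euclidean, then $\chi(T)\geq0$. Let $U$
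be a proper subset of $T$. Then $b_k(W_U)=0$ for $k\geq2$. This is clear if $U$
is Euclidean, and otherwise it follows from the Vanishing Theorem and
Lemma~\ref{6.1}(3). There are $s,t\in T$ with $m(s,t)=\infty$, and so
$$W_T=W_{T-\{s\}}*_{W_{T-\{s,t\}}}W_{T-\{t\}}.$$
The Mayer--Vietoris sequence gives $b_k(W_T)=0$ for $k\geq3$. As $T$ is
fibered, $b_0(W_T)=b_1(W_T)=0$. Therefore $\chi(T)=b_2(W_T)\geq0$.
\end{proof}

\begin{example}
The homology condition in Theorem~\ref{7.2} is needed in general. Let $W$ be
the reflection group of a Coxeter simplex of finite volume in hyperbolic
$6$-space; see \cite{Humphreys}, \S 6.9. Every proper subset of $S$ is
Euclidean, and $\chi(S)<0$ by the Gauss--Bonnet theorem. However, $E$ is a
$5$-sphere, and so $W$ does not have the Howson property.
\end{example}

\section{The Distortion Theorem}

The fibered subsets of $S$ can be listed by induction on their size. Indeed,
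let $T$ be nonspherical, and let $\cS$ consist of the sets that are maximal
among the proper fibered subsets of $T$. By Lemma~\ref{6.1} and the Vanishing
Theorem, $T$ fails to be fibered exactly when $\cS$ is isolated, the complex
$N(\cS)$ on $T$ is $2$-Leray, and $\chi(T)<\sum_{U\in\cS}\chi(U)$. Thus the
condition in our last theorem can also be checked on the Coxeter diagram.

\begin{theorem}\label{8.1}
{\rm (The Distortion Theorem)}
Let $(W,S)$ have finite rank. All finitely generated subgroups of $W$ are
undistorted if and only if every fibered subset of $S$ has an affine component.
\end{theorem}
\begin{proof}
The property of having no distorted finitely generated subgroup passes to
finitely generated subgroups and to overgroups of finite index.

Assume that every fibered subset has an affine component. We use induction on
$|S|$, and we may suppose that $W$ is infinite. If $S$ is not fibered, then the
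members of $\cT$ are proper subsets of $S$, and the conclusion follows from
Props.~\ref{5.2} and \ref{2.3}. If $S$ is fibered, then $W$ has a subgroup
$\Z^n\times W_U$ of finite index with $U\neq S$. Let $H$ be a finitely
generated subgroup of this product. Its projection to $W_U$ is undistorted.
Hence an element of $H$ of length $r$ is the product of a word of length $O(r)$
in the generators of $H$ and an element of $H\cap\Z^n$ of length $O(r)$.
Subgroups of $\Z^n$ are undistorted, and so $H$ is undistorted.

Conversely, let $T$ be fibered with no affine component. Each nonspherical
component of $T$ generates a group containing a free group $F_2$ of rank two.
If there are two such components, then $W$ contains $F_2\times F_2$. This group
has a finitely generated subgroup with unsolvable membership problem, by
Mihailova \cite{Mihailova}, and such a subgroup is distorted. We may therefore
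discard the spherical components and assume that $T$ is irreducible.

Let $G$ have finite index in $W_T$, and let $\phi:G\to\Z$ be onto with finitely
generated kernel $B$. Then $B$ is infinite. Suppose that $B$ is undistorted.
Generate $G$ by finitely many generators of $B$ and an element $t$ with
$\phi(t)=1$, so that $|\phi(g)|\leq|g|$ for all $g$. If $|a|=r$, follow the
path $at^{\pm j}$ in a direction in which $|\phi|$ increases, until
$|\phi|=r$. This takes at most $r$ steps, and
$|at^{\pm j}|\geq\max(j,r-j)\geq r/2$. Two endpoints of such paths with the
same value of $\phi$ are joined inside their coset of $B$ by a path of length
$O(r)$, all of whose vertices have length at least $r$. The group $B$ has an
element of length $r$, and from it both values $\pm r$ can be reached. Hence
any two elements of length $r$ are joined, outside the open ball of radius
$r/2$, by a path of length $O(r)$.

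Thus $W_T$ is one-ended and has linear divergence. But the divergence of a
one-ended, irreducible, nonaffine Coxeter group is at least quadratic, by
Theorem 1.1 of Dani, Naqvi, Soroko, and Thomas \cite{DNST}. Therefore $B$ is
distorted.
\end{proof}

\end{document}
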